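# Computing the k-Edge-Connected Components of a Digraph for All k in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The $k$-edge-connected components of an undirected graph can be computed for all $k$ in almost-linear time. For general sparse digraphs, subquadratic algorithms were known only for $k\le 4$. For larger $k$, the best bounds were essentially those of Schnorr (1979) and of Nagamochi and Watanabe (1993), which amount to one maximum flow per vertex.

We give a randomized algorithm that computes the $k$-edge-connected components of an arbitrary digraph with $m$ edges, **for all $k$ simultaneously**, in $O(m^{1.933})$ time. Nothing is assumed about the connectivity or the degrees of the input. We also compute the edge connectivity from one source to every other vertex in $O(m^{1.915})$ time.

There are two main ingredients. The first is a way to unroll a digraph so that few nodes meet all of its large strongly connected subgraphs, while small cut values can still be read off exactly. The second is a refinement procedure in which every test is decided by a cut that splits only one of the current groups of vertices. This lets all groups share one linear system.

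## 1 Introduction

Let $G=(V,E)$ be a digraph with $n$ vertices and $m$ edges. Parallel edges are allowed and are counted in $m$. We write $\lambda(u,v)$ for the maximum number of edge-disjoint paths from $u$ to $v$. Two vertices are *$k$-edge-connected* if $\lambda(u,v)\ge k$ and $\lambda(v,u)\ge k$. This is an equivalence relation, and its classes are the *$k$-edge-connected components*, or *$k$-ECCs*.

The $(k+1)$-ECCs refine the $k$-ECCs. The components for all $k$ therefore form a tree with $O(n)$ nodes, which we call the *component tree*. Each internal node is labelled with the largest $k$ for which it is a $k$-ECC. The label of the nearest common ancestor of $u$ and $v$ is then $\min\{\lambda(u,v),\lambda(v,u)\}$. This tree is the directed counterpart of the values stored in a Gomory–Hu tree.

For undirected graphs, the component tree can be found in almost-linear time [1], and the $k$-ECCs in linear time for fixed $k$ [17]. For digraphs, Schnorr [23] builds the tree with $O(n\log n)$ maximum flows. Nagamochi and Watanabe [20] find the $k$-ECCs in $O(mn\min\{k,n,\sqrt m\})$ time. Linear time is known for $k\le3$ [14].

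Georgiadis, Kipouridis, Kosinas, Papadopoulos and Parotsidis [15] recently obtained $\widetilde O(m\sqrt n)$ time for $k=4$. They also compute the $(k+2)$-ECCs in $\widetilde O(k^2m\sqrt n)$ time when the input is itself $k$-edge-connected. They leave open whether $o(mn)$ time is possible in general digraphs for any fixed $k>4$.

### 1.1 Our results

Throughout, $\omega\in[9/4,3]$ is an upper bound on the exponent of matrix multiplication. The decimal exponents below use $\omega=2.371339$ [3]. All algorithms are Monte Carlo and succeed with high probability (w.h.p.), that is, with probability at least $1-m^{-c}$ for any desired constant $c$.

**Theorem 1.** *The component tree of any digraph can be computed in time*
$$m^{2-\frac{3-\omega}{7+\omega}+o(1)}=O(m^{1.933}).$$

Theorem 1 follows from a bound whose dependence on $k$ is polynomial.

**Theorem 2.** *For any $k$, the $i$-ECCs of any digraph for all $i\le k$ can be computed in time*
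$$k^{(5+\omega)/2}\,m^{(1+\omega)/2+o(1)}=O(k^{3.686}m^{1.686}).$$

Use Theorem 2 when $m\le n^{1.41}$, and the $\widetilde O((kn)^\omega)$ algorithm of Akmal and Jin [2] otherwise. This gives $O(mn^{0.97})$ time for every fixed $k$ and at every density, which answers the question of [15].

The same tools apply to connectivity in one direction.

**Theorem 3.** *Given a vertex $s$ of a digraph, the values $\lambda(s,v)$ for all $v\ne s$ can be computed in time*
$$m^{2-\frac{3-\omega}{5+\omega}+o(1)}=O(m^{1.915}).$$

Two applications of Theorem 3 give the value of a minimum directed cut that separates a given terminal set. With the recently announced bound $\omega=9/4$ [21], the exponents in Theorems 1 and 3 drop below $1.919$ and $1.897$.

These bounds are far from linear. They concern unit capacities, and for unbounded $k$ they improve on $O(mn)$ only in sparse digraphs. Whether $k^{O(1)}m^{1+o(1)}$ time is achievable is left open.

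### 1.2 Related work

Cheung, Lau and Leung [8] express edge connectivities as ranks of matrices. They obtain all of them in $O(m^\omega)$ time, and they solve the single-source problem much faster in *acyclic* digraphs, where their linear system is triangular. Haeupler, Jiang and Saranurak [16] transfer flow algorithms from acyclic to general digraphs, at the cost of an $n^{o(1)}$ approximation factor.

The global minimum cut of a digraph can now be found in almost-linear time [12], but it does not determine the components. With arbitrary capacities, Krauthgamer and Trabelsi [18] reduce satisfiability problems to single-source maximum flow.

### 1.3 Overview of our techniques

**Unrolling.** We use an expander hierarchy to choose a few *bundles* of edges whose removal leaves only small strongly connected components. We then take $T$ copies of the graph, indexed by time. A bundled edge advances time by one step. Its last copy returns to time 1 through a *hub* shared by the bundle.

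Every flow lifts to a flow of $T$ times the value. Conversely, a cut with $\lambda$ edges lifts to a cut of size $\lambda T+\lambda m^{o(1)}$, because almost all of each bundle lies on one side of it. Taking $T=km^{o(1)}$ makes the error vanish after rounding. Without the hubs, the unrolled graph has only small strongly connected components, so its linear system can be solved quickly.

**Refining all components together.** We pass from the $j$-ECCs to the $(j+1)$-ECCs by maintaining groups of vertices and testing them with connectivity queries. We cannot afford a pass over the graph for each group. We show that every test with a positive answer has a witness cut that splits just one group and just one $j$-ECC. After tying each group together with a gadget, the witness is therefore still a small cut.

An expander decomposition of the resulting graph breaks few groups, and those can be treated individually. Inside an expander, one side of the witness is small, so random sets of queries can be merged without changing their answers.

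### 1.4 Comparison to previous work

Our starting point is the characterization of components by minimum out-sets from [14, 15] (Lemma 7 below). The two steps that [15] identify as obstacles are a fast decomposition into components and the computation of "good partitions" at vertices of low connectivity. We need neither step, and we use no local search.

Several of the tools are borrowed:

- The rank formula is that of [8].
- Expander hierarchies go back to Pătraşcu and Thorup [22]. Directed versions, and the idea of attaching a star to each expander, appear in [4, 5, 16].
- Time-expanded networks are due to Ford and Fulkerson [13].
- The refinement uses least elements in a random order, as in Cohen [9], with a halving argument similar to Fineman's [10].
- Random merging of terminals is in the spirit of isolating cuts [19].

To our knowledge, the exact unrolling through hubs (Lemma 10) and the sharing of one linear system among all groups (Section 6) are new.

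## 2 Technical Overview

### 2.1 Preliminaries and notation

We discard loops and isolated vertices of the input, so $n=O(m)$. The notation $\widehat O(\cdot)$ hides factors $m^{o(1)}$. "SCC" stands for strongly connected component.

For a vertex set $X$, let $\mathit{out}(X)$ be the number of edges leaving $X$, and let $\mathit{vol}(X)$ be the sum of the in- and out-degrees in $X$. If $\mathit{out}(X)=j$, we call $X$ a *$j$-out set*. The set $X$ *splits* $Y$ if both $Y\cap X$ and $Y\setminus X$ are nonempty. For vertex sets $A$ and $B$, $\lambda(A,B)$ is the least $\mathit{out}(X)$ with $A\subseteq X$ and $B\cap X=\emptyset$. It is $\infty$ if $A$ and $B$ meet.

A maximum flow takes $\widehat O(m)$ time [7]. We use two further known facts.

**Directed expander decomposition** [6, 11, 24]. *Let $H$ be a digraph with $M$ edges, possibly with loops and parallel edges, and let $0<\varphi<1$. In $M^{1+o(1)}/\varphi$ time one can find, w.h.p., a set $B$ of at most $\gamma_0\varphi M$ edges, where $\gamma_0=M^{o(1)}$, with the following property. For every SCC $D$ of $H-B$ and every $Y\subseteq D$, the number of edges from $Y$ to $D\setminus Y$ is at least $\varphi\min\{\mathit{vol}(Y),\mathit{vol}(D\setminus Y)\}$, with volumes taken in $H[D]$.*

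**Rank formula** (see [8]). *Let $\mathcal N$ be a loopless digraph with $N$ nodes. Let $K[x,y]$ be an independent random element of $\mathbb F_p$ for each arc $(x,y)$, and zero elsewhere. Let $W$ be the identity matrix minus $K$. Fix disjoint node sets $A$ and $B$. With probability $1-O(N/p)$, the matrix $W$ is invertible and the rank of $W^{-1}[A,B]$ equals the maximum number of node-disjoint paths from $A$ to $B$.*

To recall the reason, Jacobi's identity relates each minor of $W^{-1}$ to the complementary minor of $W$. The monomials of the latter correspond to systems of disjoint paths and cycles, and the Schwartz–Zippel lemma applies. That lemma also shows that any fixed principal submatrix of $W$ is invertible with probability $1-O(N/p)$. We take a prime $p=m^{O(1)}$ large enough for all these events to hold w.h.p.

### 2.2 Small and large connectivities

For an integer $1\le\kappa\le m^{1/7}$, put
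$$\sigma=\lceil\sqrt{\kappa m}\,\rceil,\qquad \mathcal T(\kappa)=\kappa^{(3+\omega)/2}\,m^{(1+\omega)/2}.$$
Most of the paper is devoted to the following proposition.

**Proposition 4.** *Let $j\ge1$ and $\kappa=j+1\le m^{1/7}$. Given the $j$-ECCs of $G$, the $(j+1)$-ECCs can be computed in $\widehat O(\mathcal T(\kappa))$ time.*

Large connectivities are easier, because few vertices have large degree.

**Proposition 5.** *Given the $k$-ECCs of $G$, the part of the component tree below them can be computed in $\widehat O(m^2/k)$ time.*

These propositions are proved in Sections 6 and 3, respectively.

### 2.3 Proof of the main theorems

*Proof of Theorems 1 and 2.* The 1-ECCs are the SCCs. For $k\le m^{1/7}$, apply Proposition 4 with $j=1,\dots,k-1$. The total time is $\widehat O(k\,\mathcal T(k))$, which is the bound of Theorem 2.

Now take $k=\lceil m^{(3-\omega)/(7+\omega)}\rceil$, for which $k\,\mathcal T(k)=O(m^2/k)$, and finish with Proposition 5. This proves Theorem 1. For $k>m^{1/7}$, the bound of Theorem 2 exceeds that of Theorem 1, so Theorem 2 holds there too. ∎

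## 3 Minimum out-sets

Fix $j\ge1$, a $j$-ECC $C$, and a *root* $s\in C$.

**Lemma 6.** *Let $X$ and $Y$ be $j$-out sets that avoid $s$ and share a vertex of $C$. Then $X\cap Y$ and $X\cup Y$ are $j$-out sets.*

*Proof.* Both sets separate a vertex of $C$ from $s$, so each has at least $j$ outgoing edges. By submodularity they have at most $2j$ together. ∎

For $v\in C$, Lemma 6 shows that if some $j$-out set contains $v$ and avoids $s$, then there is an inclusion-wise minimum one. As in [15], we denote it by $M(v)$, and we write $M(v)=\bot$ if there is none. We define $M_R(v)$ in the same way in the reverse graph. Minimality gives
$$u\in M(v)\cap C\ \Longrightarrow\ M(u)\ne\bot\ \text{ and }\ M(u)\subseteq M(v).\tag{1}$$

**Lemma 7** ([14, 15]). *Two vertices $u,v\in C$ are $(j+1)$-edge-connected if and only if $M(u)=M(v)$ and $M_R(u)=M_R(v)$.*

*Proof.* Vertices that are $(j+1)$-edge-connected lie in the same $j$-out sets, both in $G$ and in its reverse. This proves one direction. For the other, suppose that a $j$-out set $X$ contains $u$ but not $v$. If $s\notin X$, then $M(u)\subseteq X$, so $M(u)\neq M(v)$. If $s\in X$, then $M_R(v)\subseteq V\setminus X$, so $M_R(u)\ne M_R(v)$. ∎

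The next lemma will let us work on all the $j$-ECCs at once.

**Lemma 8.** *A $j$-out set splits at most one $j$-ECC.*

*Proof.* Let $X$ be a $j$-out set. Let $u,u'\in X$ and $v,v'\notin X$, where $u,v$ are $j$-edge-connected and so are $u',v'$. Take $j$ edge-disjoint paths from $u$ to $v$. Each of them uses exactly one outgoing edge of $X$. It therefore stays inside $X$ before that edge and outside $X$ after it. The same holds for $u'$ and $v'$.

Join the initial parts of one family to the final parts of the other. This gives $\lambda(u,v')\ge j$ and $\lambda(u',v)\ge j$. Every step of the cycle $u,v',u',v,u$ now has connectivity at least $j$, so all four vertices lie in one $j$-ECC. ∎

*Proof of Proposition 5.* At most $m/k$ vertices lie in $k$-ECCs with more than one vertex, since each of them has out-degree at least $k$. We process each such component $Y$ recursively.

Choose $s\in Y$ uniformly at random. For every other $v\in Y$, two maximum flows give $j(v)=\min\{\lambda(v,s),\lambda(s,v)\}$ and the sets $M(v)$ and $M_R(v)$ for $j=j(v)$. The values $j(v)$ determine the components that contain $s$. By Lemma 7, grouping the vertices by the triple $(j(v),M(v),M_R(v))$ gives the maximal components inside $Y$ that avoid $s$. We recurse on these.

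The components inside $Y$ with more than $|Y|/2$ vertices form a chain. With probability at least $1/2$, the vertex $s$ lies in all of them, and then every recursive call has at most half the size. So the recursion has depth $O(\log m)$ w.h.p., and each depth uses $O(m/k)$ maximum flows. ∎

## 4 Unrolling a digraph

In this section, $H$ is a loopless digraph with $O(m)$ edges.

### 4.1 Bundles

For an edge set $F$ and a vertex set $X$, let $t_F(X)$ be the number of edges of $F$ with tail in $X$. Let $h_F(X)$ be the number of edges of $F$ with head outside $X$.

**Lemma 9.** *In $\widehat O(m^2/\sigma)$ time we can find a set $Z_1$ of at most $\sigma$ edges, a family of $\widehat O(m/\sigma)$ disjoint edge sets called bundles, and a number $1\le\gamma\le m^{o(1)}$, such that:*

1. *After deleting $Z_1$ and the bundles, every SCC that contains an edge has volume at most $\sigma$ in $H$.*
2. *For every vertex set $X$, we have $\sum_F\min\{t_F(X),h_F(X)\}\le\gamma\cdot\mathit{out}(X)$, where $F$ ranges over the bundles.*

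*Proof.* Let $m'=|E(H)|$ and $E_1=E(H)$. While $|E_i|>\sigma$, we define $E_{i+1}$ as follows. For each edge of $E_i$, add $\lceil m'/|E_i|\rceil$ loops at each of its endpoints. The resulting graph has at most $5m'$ edges. Apply the expander decomposition to it with $\varphi=|E_i|/(10\gamma_0m')$, and let $E_{i+1}$ be the set of removed edges of $H$.

Then $|E_{i+1}|\le|E_i|/2$, and the step takes $\widehat O(m^2/\sigma)$ time. The process stops at some index $\ell=O(\log m)$, and we set $Z_1=E_\ell$.

For each $i<\ell$ and each SCC $D$ of $H-E_{i+1}$ with $\mathit{vol}(D)>\sigma$, form a bundle from the edges of $E_i$ that have both ends in $D$. An edge that occurs in several bundles is kept in only one of them. There are $O(m/\sigma)$ bundles for each $i$.

For (1), let $Q$ be a remaining SCC that contains an edge. Take the largest $i$ such that $Q$ contains an edge $e\in E_i$. Then $i<\ell$, and $Q$ has no edge of $E_{i+1}$. Hence $Q$ lies in an SCC $D$ of $H-E_{i+1}$. Since $e$ is in no bundle, $\mathit{vol}(D)\le\sigma$.

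For (2), let $F$ be the bundle of $(i,D)$. The added loops give $D\cap X$ volume at least $t_F(X)\,m'/|E_i|$, and they give $D\setminus X$ volume at least $h_F(X)\,m'/|E_i|$. So at least $\min\{t_F(X),h_F(X)\}/(10\gamma_0)$ edges go from $D\cap X$ to $D\setminus X$. For fixed $i$ the sets $D$ are disjoint. Thus (2) holds with $\gamma=10\gamma_0\ell$. ∎

### 4.2 The unrolled network

Let $T=\lceil\gamma\kappa\rceil=\widehat O(\kappa)$. The network $\mathcal N$ has the following nodes.

- For every time $\tau\in\{1,\dots,T\}$ and every vertex $v$, there are $\min\{\kappa,\deg v\}$ *slots of $v$ at time $\tau$*. Here $\deg v$ is the total degree.
- For every edge $e$, there are nodes $e^1,\dots,e^T$. A bundled edge has one more node, $e^0$.
- For every bundle, there is a *hub* consisting of $\kappa T$ nodes.

An edge $e=(u,v)$ contributes the following arcs.

- For $1\le\tau\le T$, every slot of $u$ at time $\tau$ has an arc to $e^\tau$.
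- If $e$ is not bundled, $e^\tau$ has an arc to every slot of $v$ at time $\tau$.
- If $e$ is bundled, then for $0\le\tau<T$ the node $e^\tau$ has an arc to every slot of $v$ at time $\tau+1$. Also, $e^T$ has an arc to every node of the hub of its bundle, and every node of that hub has an arc to $e^0$.

The network has $\widehat O(mT)$ nodes and $O(m\kappa T)$ arcs.

**Lemma 10.** *Let $A$ and $B$ be disjoint vertex sets of $H$. Let $\rho$ be the maximum number of node-disjoint paths in $\mathcal N$ from the slots of $A$ to the slots of $B$. Then*
$$\min\{\kappa,\lfloor\rho/T\rfloor\}=\min\{\kappa,\lambda(A,B)\}.$$

*Proof.* Write $\lambda=\lambda(A,B)$ and $\mu=\min\{\kappa,\lambda\}$.

*Lower bound.* We show that $\rho\ge\mu T$. Take $\mu$ edge-disjoint simple paths from $A$ to $B$. A vertex $v$ lies on at most $\min\{\kappa,\deg v\}$ of them, so we can give these paths distinct slot indices at $v$.

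Lift each path from each of the $T$ starting times. A bundled edge advances the time by one, and it passes from time $T$ to time 1 through $e^T$, the hub and $e^0$. Since this change of time is a permutation, the $\mu T$ lifted walks are pairwise disjoint outside the hubs.

A set of fewer than $\mu T\le\kappa T$ nodes misses at least one node of every hub. It also misses all the non-hub nodes of some lifted walk. Hence it does not separate the slots of $A$ from those of $B$, and Menger's theorem gives $\rho\ge\mu T$.

*Upper bound.* Suppose that $\lambda<\kappa$. Let $X$ be a $\lambda$-out set that contains $A$ and avoids $B$. Delete $e^1,\dots,e^T$ for each edge $e$ leaving $X$. Then treat each bundle $F$ as follows.

- If $t_F(X)\le h_F(X)$, call its hub *outer*, and delete $e^T$ for each $e\in F$ with tail in $X$.
- Otherwise call its hub *inner*, and delete $e^0$ for each $e\in F$ with head outside $X$.

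Consider the following surviving nodes: the slots of vertices in $X$, the nodes $e^\tau$ with $\tau\ge1$ whose edge has both ends in $X$, the nodes of inner hubs, and the nodes $e^0$ whose edge has its head in $X$. By the deletion rules, no surviving arc leaves this set. The set contains the slots of $A$ and none of the slots of $B$.

By Lemma 9(2), we deleted at most $\lambda T+\gamma\lambda<(\lambda+1)T$ nodes. So $\lfloor\rho/T\rfloor\le\lambda$. ∎

**Lemma 11.** *Delete from $\mathcal N$ the hubs and all nodes of the edges in $Z_1$. Then every SCC has at most $2\sigma$ nodes.*

*Proof.* Time never decreases along a remaining arc, and it increases across each bundled edge. So an SCC with more than one node lives at a single time and uses no bundled edge. It projects into one of the SCCs of Lemma 9(1), and such an SCC has at most $2\sigma$ nodes at each time. ∎

## 5 Answering many connectivity queries

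We represent vertex sets of $G$ by extra vertices.

- A *local source port* for $Y\subseteq V$ is a new vertex with $\kappa$ parallel edges to each vertex of $Y$.
- A *remote source port* for $Y$ is a new vertex with $\kappa$ parallel edges to an auxiliary vertex, which in turn has $\kappa$ parallel edges to each vertex of $Y$. The first $\kappa$ edges are called *remote edges*.

*Sink ports* are defined symmetrically. Ports create no new paths between vertices of $G$. Once truncated at $\kappa$, the connectivity from a source port to a set of sink ports equals the connectivity between the sets they represent.

**Proposition 12.** *Suppose that we are given the following.*

- *A set $Z_0$ of $\widehat O(\sigma)$ edges of $G$, and a partition of $V$ into regions, such that every walk of $G-Z_0$ with both ends in a region stays in that region.*
- *Ports with $O(m)$ edges in total, of which $\widehat O(\sigma/\kappa)$ are remote. Each local port represents a subset of a single region. In each region, $O(\sigma/\kappa)$ of the local ports are marked.*
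- *A list of $O(m/\kappa)$ queries $(a,B)$, where $a$ is a source port and $B$ is a set of one or two sink ports. For each $b\in B$, either one of $a,b$ is remote, or both belong to the same region and one of them is marked.*

*Then $\min\{\kappa,\lambda(a,B)\}$ can be computed for all the queries in $\widehat O(\mathcal T(\kappa))$ time.*

*Proof.* Let $H$ be $G$ together with the ports. Build $\mathcal N$ from $H$, and let $W$ be the random matrix of the rank formula. In matrix indices, we identify a port with its $\kappa T$ slots. By Lemma 10, it suffices to find the rank of $W^{-1}[a,B]$ for each query.

Let $Z$ consist of $Z_0$, $Z_1$ and the remote edges. Let $U$ consist of the hubs and all nodes of the edges in $Z$, and let $J$ be the set of remaining nodes. Since $\kappa m/\sigma\le\sigma$, we have $|U|=\widehat O(\sigma T)$. Put $W_0=W[J,J]$.

*Solving with $W_0$.* By Lemma 11, a topological order makes $W_0$ block triangular, with diagonal blocks of order at most $2\sigma$. Invert these blocks. A system in $W_0$ or its transpose with $r=\widehat O(\sigma T)$ right-hand sides can then be solved by block substitution. Each off-diagonal entry costs $O(r)$, and a diagonal block of order $d$ costs $\widehat O(\sigma T\,d^{\omega-1})$. The total, including the inversions, is
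$$\widehat O\big(mT\cdot\sigma T\cdot(\kappa+\sigma^{\omega-2})\big)=\widehat O(m\kappa^2\sigma^{\omega-1})=\widehat O(\mathcal T(\kappa)).\tag{2}$$
Here we used $\kappa\le\sigma^{1/4}\le\sigma^{\omega-2}$, which follows from $\kappa\le m^{1/7}$.

*The contribution of $U$.* Define
$$R=W[U,J]\,W_0^{-1},\qquad \Sigma=W[U,U]-R\,W[J,U],\qquad L=W_0^{-1}\big(W[J,U]\,\Sigma^{-1}\big).$$
The block inversion formula gives
$$W^{-1}[a,B]=W_0^{-1}[a,B]+L[a,U]\,R[U,B].\tag{3}$$

Computing $R$, $\Sigma$ and $L$ takes two solves, two products of a sparse matrix with a dense one, and one inversion of order $|U|$. Each of these is within the bound (2).

For one query, the product in (3) and the final rank computation cost $\widehat O(\sigma T(\kappa T)^{\omega-1})$. Over all queries this is $\widehat O(mT\cdot\sigma T\cdot(\kappa T)^{\omega-2})$. It is within (2) because $\kappa T=\widehat O(\sigma)$.

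*The direct term.* It remains to find $W_0^{-1}[a,b]$ for $b\in B$. If $a$ or $b$ is remote, then no walk in $\mathcal N-U$ leads from $a$ to $b$, and the block is zero.

Otherwise both ports belong to a region $P$. Let $J_P$ be the set of nodes of $J$ that come from the vertices of $P$, the local ports of $P$, and the edges among these. Every walk in $\mathcal N-U$ with both ends in $J_P$ stays in $J_P$. Hence $W_0$ is block triangular with $W[J_P,J_P]$ as a diagonal block, and
$$W_0^{-1}[J_P,J_P]=W[J_P,J_P]^{-1}.$$

We compute the rows of this inverse for the marked source ports, and its columns for the marked sink ports. This is a solve with $O(\sigma T)$ right-hand sides that touches only $J_P$. The sets $J_P$ are disjoint, so all regions together stay within (2). ∎

## 6 Refining all components together

We now prove Proposition 4. Let $\kappa=j+1$. A *class* is a $j$-ECC with at least two vertices, and a *terminal* is a vertex of a class. Every terminal has out-degree at least $j$, so there are $O(m/\kappa)$ terminals.

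Fix a root in each class. The set $M(v)$ always refers to the root of the class of $v$. By Lemma 7, it suffices to partition each class according to $M(v)$, and then to do the same in the reverse graph. We never compute the sets $M(v)$ themselves.

### 6.1 Groups and witnesses

For each class $C$ with root $s$, we maintain a sequence $\Gamma_1,\dots,\Gamma_r$ of disjoint subsets of $C\setminus\{s\}$, called *groups*. The sequence is *admissible* if $r\le1$, or if $M(v)\ne\bot$ for every member $v$ of every group and the following two conditions hold.

- **(G1)** If $v\in\Gamma_i$, then $M(v)$ meets no group $\Gamma_h$ with $h<i$.
- **(G2)** For each $i$, some vertex of $C$ belongs to $M(v)$ for all $v\in\Gamma_i$.

A *test* in a group $\Gamma$ is a pair $(u,S)$ with $u\in\Gamma$ and $S\subseteq\Gamma\setminus\{u\}$. It is *positive* if $\lambda(u,S\cup\{s\})\le j$. Equivalently, it is positive if $M(u)$ exists and avoids $S$.

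**Lemma 13.** *Suppose that the groups are admissible. Let $(u,S)$ be a positive test in a group $\Gamma$ of the class $C$. Then there is a $j$-out set $X$ that contains $u$, avoids $S\cup\{s\}$, splits no class other than $C$, and splits no group other than $\Gamma$.*

*Proof.* Start with $X=M(u)$. Suppose that $X$ splits a group $\Gamma'\neq\Gamma$ of $C$. By (G1), $\Gamma'$ comes after $\Gamma$.

Choose $w\in X\cap\Gamma'$. By minimality, $M(w)\subseteq X$. So $X$ contains the common vertex that (G2) provides for $\Gamma'$. By Lemma 6, we can add the sets $M(w')$ for $w'\in\Gamma'$ to $X$ one at a time, and $X$ remains a $j$-out set that avoids $s$. By (G1), the added sets meet neither $\Gamma$ nor any earlier group.

Repeat this until no such $\Gamma'$ remains. The final set has the same intersection with $\Gamma$ as $M(u)$, so it avoids $S$. It splits $C$, so by Lemma 8 it splits no other class. It therefore splits no group of another class either. ∎

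We call such a set $X$ a *witness* for the test.

### 6.2 Batches of tests

A *batch* has one of two forms.

- **Type I.** Each group $\Gamma$ has one set $S\subseteq\Gamma$, possibly empty. The tests are $(u,S)$ for all $u\in\Gamma\setminus S$.
- **Type II.** Each group $\Gamma$ has one vertex $u\in\Gamma$. The tests are $(u,\{v\})$ for all $v\in\Gamma\setminus\{u\}$.

In either form, the tests of a group share one of their two arguments.

**Lemma 14.** *If the groups are admissible, a batch can be answered in $\widehat O(\mathcal T(\kappa))$ time.*

*Proof.* We first construct the regions.

*Regions.* Form $G^+$ from $G$ by adding $\kappa$ loops at every terminal, and a gadget for every class and every group $Y$. The gadget has two new vertices $x_Y$ and $y_Y$. It has $\kappa$ parallel edges from each vertex of $Y$ to $x_Y$, from $x_Y$ to $y_Y$, and from $y_Y$ to each vertex of $Y$. The graph $G^+$ has $O(m)$ edges.

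Apply the expander decomposition to $G^+$ with $\varphi=\kappa/\sigma$. It takes $\widehat O(m\sigma/\kappa)$ time and removes a set $B^+$ of $\widehat O(\sigma)$ edges. Let $Z_0=B^+\cap E$. The regions are the intersections of $V$ with the SCCs of $G^+-B^+$. They have the property that Proposition 12 requires.

Call a class or a group *broken* if it is not contained in one region. Its gadget has then lost all $\kappa$ copies of some edge. So only $\widehat O(\sigma/\kappa)$ classes and groups are broken. If a group is broken, so is its class.

Now let $X$ be a witness for a test in a group $\Gamma$ of a class $C$. Extend $X$ to $G^+$ as follows. If $X$ does not split $Y$, put both $x_Y$ and $y_Y$ on the same side as $Y$. If $X$ splits $Y$, which is possible only for $Y=\Gamma$ and $Y=C$, put $x_Y$ inside and $y_Y$ outside. The extended set has at most $j+2\kappa\le3\kappa$ outgoing edges.

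In each SCC of $G^+-B^+$, one of its two sides therefore has volume at most $3\kappa/\varphi=3\sigma$. Since each terminal carries $\kappa$ loops, we obtain:

> $(*)$ For every region $P$, one of $P\cap X$ and $P\setminus X$ contains at most $3\sigma/\kappa$ terminals.

*Ports.* Give the terminals independent uniform colors from a palette of size $\lceil12\sigma/\kappa\rceil$. The only exception is that, in a batch of type I, each set $S$ receives a single random color. For each region, and each color that occurs in it, create a marked source port and a marked sink port for the terminals of that color in that region.

Create a remote port for the root of each broken class, and for the shared argument of each broken group. The remaining roots and test arguments get unmarked local ports, one for each distinct source set or sink set. An empty set $S$ gets no port and is omitted from the queries. All these ports have $O(m)$ edges in total.

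*Queries.* Consider a test $(u,S)$ with root $s$. If its group is broken, we query $\lambda(u,S\cup\{s\})$ directly. This is allowed, because the port of $s$ is remote, and so is the port of $u$ or that of $S$.

If the group lies in a region $P$, we make two queries.

1. Replace $u$ by the set of terminals in $P$ that have the color of $u$. Keep $S$ and $s$.
2. Keep $u$. Replace $S$ by the set of terminals in $P$ that have the color of $S$. If the class is not broken, replace $s$ in the same way. Otherwise use the remote port of $s$.

All these queries are allowed by Proposition 12. We declare the test positive if one of its queries returns a value of at most $j$.

*Correctness.* Enlarging the source set or the sink set cannot decrease the connectivity. So a negative test is never declared positive.

Let the test be positive, with its group inside $P$, and fix a witness $X$. The witness does not depend on the colors. By $(*)$ there are two cases.

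- Suppose that $P\setminus X$ has at most $3\sigma/\kappa$ terminals. With probability at least $3/4$, none of them has the color of $u$. Then $X$ is also a cut for query 1.
- Suppose that $P\cap X$ has at most $3\sigma/\kappa$ terminals. These lie outside $S\cup\{s\}$. With probability at least $1/2$, none of them has the color of $S$ or of $s$. Then $X$ is also a cut for query 2.

Repeating with $O(\log m)$ independent colorings answers all tests correctly w.h.p. ∎

### 6.3 Proof of Proposition 4

Start with the single group $C\setminus\{s\}$ in each class. A batch of type I with $S=\emptyset$ finds the vertices with $M(v)=\bot$. We output them together with $s$ as one part, and remove them from the group. We then repeat the following round on all groups at once, until no group remains.

> **One round.**
> 1. Order each group $\Gamma$ uniformly at random. For each $v\in\Gamma$, find the first element $p(v)$ of $M(v)\cap\Gamma$.
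> 2. Replace $\Gamma$ by the nonempty sets $\Gamma_p=\{v\in\Gamma:p(v)=p\}$, listed in the order of their pivots $p$.
> 3. In each $\Gamma_p$, find $\Gamma_p\cap M(p)$ by a batch of type II. Output this set as one part, and remove it from the group.

*The groups stay admissible.* By (1), if $u\in M(v)\cap\Gamma$, then $p(u)$ does not precede $p(v)$. So step 2 preserves (G1). The pivot $p$ is a common vertex for (G2), and removing vertices from groups preserves both conditions. Also by (1), $p(p)=p$ for every pivot. Thus $p\in\Gamma_p$, and the batch in step 3 is legal.

*The parts are correct.* A vertex $v\in\Gamma_p\cap M(p)$ satisfies $p\in M(v)$ and $v\in M(p)$, so $M(v)=M(p)$ by (1). Conversely, vertices with equal $M$-sets always stay in the same group and are removed together.

*There are $O(\log m)$ rounds.* Fix a vertex $v$ in a group $\Gamma$, and let $A=M(v)\cap\Gamma$. The pivot $p=p(v)$ is uniform in $A$. If $v$ survives the round, its new set $A$ is contained in
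$$\{u\in A: M(p)\subsetneq M(u)\}.$$
At most $|A|^2/2$ ordered pairs $(p,u)$ in $A$ satisfy this strict inclusion. Counting $|A|$ as zero once $v$ has been removed, each round thus at least halves $|A|$ in expectation. While $v$ survives, $A$ contains $v$. Hence all vertices are removed within $O(\log m)$ rounds w.h.p.

*Implementing step 1.* Given one set $S$ per group, a batch of type I tells us for every $v\in\Gamma$ whether $A=M(v)\cap\Gamma$ meets $S$. For $v\in S$ the answer is trivially yes.

Let $\Pi_i$ consist of the first $\min\{2^i,|\Gamma|\}$ elements of $\Gamma$, and let $b=\Theta(\log m)$ with a large enough constant. W.h.p., the first $\Pi_i$ that meets $A$ contains at most $b$ elements of $A$. Indeed, if $\Pi_i$ contains more than $b$ of them, they all miss $\Pi_{i-1}$ with probability at most $2^{-b}$.

For each $i$, draw $\Theta(b\log m)$ random subsets $Y\subseteq\Pi_i$, keeping each element with probability $1/b$. W.h.p., one of these subsets satisfies $Y\cap A=\{p(v)\}$.

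For each $Y$ and each bit position of the vertex names, run two batches. One uses the members of $Y$ whose bit is 0, and the other those whose bit is 1. The set $Y\cap A$ is a singleton exactly when, at every bit position, $A$ meets precisely one of the two sets. In that case the answers spell out the name of its element. The earliest element decoded in this way is $p(v)$. Step 1 thus uses $O(\log^4m)$ batches.

Altogether we use polylogarithmically many batches, in $G$ and in its reverse. Lemma 14 gives the time bound $\widehat O(\mathcal T(\kappa))$. By Lemma 7, the common refinement of the two resulting partitions, together with the singleton $j$-ECCs, is the partition into $(j+1)$-ECCs. ∎

## 7 Extending to single-source connectivity

*Proof of Theorem 3.* Let $k$ be a power of two within a factor 2 of $m^{(3-\omega)/(5+\omega)}$. Then $k\le m^{1/7}$ for large $m$, and $\mathcal T(k)=O(m^2/k)$.

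There are at most $m/k$ vertices of in-degree at least $k$. We handle each of them by one maximum flow, in $\widehat O(m^2/k)$ total time. A graph search finds the vertices with $\lambda(s,v)=0$.

For each $\kappa=2,4,\dots,k$, apply Proposition 12 with $Z_0=\emptyset$ and the single region $V$. Use one remote source port for $s$, and a local sink port for each vertex $v\neq s$ of in-degree at least $\kappa/2$. There are $O(m/\kappa)$ such vertices, and we obtain $\min\{\kappa,\lambda(s,v)\}$ for each of them.

If $1\le\lambda(s,v)<k$, then one of these values of $\kappa$ satisfies $\kappa/2\le\lambda(s,v)<\kappa$. For that value, $v$ is queried and its connectivity is returned exactly. So the largest value returned for $v$ is $\lambda(s,v)$. The total time is $\widehat O(\mathcal T(k)+m^2/k)=m^{2-\frac{3-\omega}{5+\omega}+o(1)}$. ∎
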